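\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{Theo}{Theorem}
\newtheorem*{Ques}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{Rem}{Remark}
\numberwithin{equation}{theorem}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\Kdim}{\operatorname{Kdim}}
\newcommand{\rK}{\operatorname{r.Kdim}}
\newcommand{\lK}{\operatorname{l.Kdim}}
\newcommand{\hF}{\widehat F}
\newcommand{\cU}{\mathcal U}
\newcommand{\cE}{\mathcal E}

\begin{document}

\title[Links between comparable primes]{Links between comparable prime ideals and the asymmetry of Krull dimension}
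\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a left and right noetherian ring in which a prime ideal is linked to a prime ideal that it properly contains. In fact, every finite partially ordered set with an arbitrary binary relation is the prime spectrum of a noetherian ring, with its inclusions and its links. By the same method we show that any two nonzero ordinals are the left and right Krull dimensions of a noetherian domain, and that every noetherian algebra is a factor ring of a noetherian domain. The constructions work over any field.
\end{abstract}

\maketitle

Throughout, $k$ is an arbitrary field, and `noetherian' means left and right noetherian.

Can two comparable prime ideals of a noetherian ring $R$ be linked? Recall that there is a \emph{link} $P\rightsquigarrow Q$ if $(P\cap Q)/PQ$ has a nonzero bimodule factor which is torsionfree as a left $R/P$-module and as a right $R/Q$-module. Links enter module theory through Jategaonkar's main lemma \cite[Theorem 12.1]{GW}: if $0<U<M$ is an affiliated series with affiliated primes $Q$ and $P$, and $U$ is essential in $M$, then $P\subsetneq Q$ or $P\rightsquigarrow Q$. Vyas proved a homological form of this lemma over right noetherian rings \cite[Theorem 1.14]{V}, and used his methods to find six equivalent conditions for $Q$ to receive no link from a larger prime \cite[Corollary 3.8]{V}. He left open the long-standing question of whether such conditions always hold, that is, whether the second alternative of the main lemma forces distinct primes to be incomparable. It does if $R$ satisfies the second layer condition or has a symmetric dimension function; see \cite[\S3]{V} and \cite{JAT}.

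We show that in general it does not. On a finite spectrum, inclusion places no restriction on links at all. The following is Theorem \ref{links}.

\begin{Theo}
Let $\Pi$ be a finite partially ordered set and let $\Gamma$ be any subset of $\Pi\times\Pi$. There is a noetherian $k$-algebra whose prime ideals can be listed as $(P_p)_{p\in\Pi}$ so that $P_p\subseteq P_q$ if and only if $p\le q$, and $P_p\rightsquigarrow P_q$ if and only if $(p,q)\in\Gamma$.
\end{Theo}

In particular, the conditions (INC1) and (INC2) of \cite{V} both fail. They fail in a ring of Krull dimension $2$, the smallest possible value, and also in a domain. The examples come from Theorem \ref{universal}, which produces a single principal ideal domain with a very large supply of noetherian subrings.

\begin{Theo}
Let $\kappa\ge |k|$ be an infinite cardinal. There is a $k$-algebra $C$ of dimension at most $\kappa$, which is a simple principal ideal domain, with the following property. Every nonzero noetherian $k$-algebra of dimension at most $\kappa$ is a factor ring of a noetherian subalgebra $T\subseteq C$ over which $C$ is finitely generated on both sides.
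\end{Theo}

The algebra in question may be $C$ itself. Then $C$ is a noetherian bimodule between $T$ and a proper prime factor of $T$, and this gives a link between comparable primes. Such a bimodule has different Krull dimensions on its two sides. One is led to the old question of whether this can happen for a noetherian ring (see the appendix to \cite{GW}). A noetherian ring which is artinian on one side is artinian on the other, and Theorem \ref{krull} says that there is no other constraint.

\begin{Theo}
For all ordinals $\lambda,\rho\ge1$ there is a $k$-algebra which is a noetherian domain of left Krull dimension $\lambda$ and right Krull dimension $\rho$.
\end{Theo}

Several neighbouring problems were settled recently. Fang and Bell disproved Jacobson's conjecture \cite{FB}, and Shaul showed that the self-injective dimension of a noetherian ring can be finite on one side only \cite{Sh}. Kase found a noetherian domain with an infinite descending chain of primes (see \cite[Example 2.9]{Ts}); that ring has no links. Earlier, Goodearl and Schofield gave a counterexample to the density condition for noetherian bimodules \cite{GS}. We do not use these results, and we know of no earlier link between comparable primes, or asymmetry of Krull dimension, in a noetherian ring.

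In \S1 we adjoin free variables to an algebra and study the resulting modules. The arguments adapt Cohn's weak algorithm and his theory of torsion modules over firs \cite{Co}, and Bergman's work on coproducts \cite{Be}. In \S2 we invert enough matrices to make the ring noetherian. The framework is Schofield's \cite{Sc,Sc2}, and the use of generic linear combinations imitates the commutative constructions of Kronecker and Nagata; compare also \cite{Co2,CS}. In \S3 we build $C$, and obtain the rings $T$ as kernels of differentials on it. The model here is the fixed ring of an involution in characteristic $2$, as in the example of Zalesskii and Neroslavskii \cite{ZN}. Links are treated in \S4, and Krull dimension in \S5, which depends only on \S\S1--2.

Modules are right modules unless we say otherwise. We use the basic properties of Krull dimension \cite[Chapter 6]{MR}, in particular that a right noetherian domain $T$ satisfies
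\[
\rK T=\sup\{\Kdim(T/J)+1 : J \text{ a nonzero right ideal}\}. \tag{K}
\]

\section{Semistable Modules over Free Extensions}

We need algebras $\Lambda=\bigoplus_{i,j}e_i\Lambda e_j$ with a possibly infinite family of orthogonal idempotents in place of a unit. Modules satisfy $M=\bigoplus_i Me_i$. We put $E=\bigoplus_i ke_i$, and a \emph{subspace} is an $E$-submodule. A module is \emph{free} if it is a direct sum of modules $e_i\Lambda$, and \emph{torsionless} if it embeds in a free module. We write $N^*=\Hom_\Lambda(N,\Lambda)$. The same terms apply to any algebra with these idempotents.

\begin{definition}\label{ranked}
We call $\Lambda$ \emph{ranked} if it is equipped with a function $\chi$ from finitely generated left and right modules to the nonnegative integers, such that:
\begin{itemize}
\item[a.)] all the modules $e_i\Lambda$ and $\Lambda e_i$ are noetherian;
\item[b.)] $\chi$ is additive on short exact sequences, and positive on nonzero torsionless modules;
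\item[c.)] $\chi(N^*)=\chi(N)$ when $N$ is torsionless;
\item[d.)] $\chi(e\Lambda)=1$ for a distinguished member $e$ of the family $(e_i)$.
\end{itemize}
\end{definition}

A reader interested only in links may take $\Lambda=k$ and $\chi=\dim_k$.

Fix a ranked algebra $\Lambda$. Let $X$ be a set of \emph{arrows} $x=e_ixe_j$, with infinitely many for each pair $(i,j)$. Adjoining them freely to $\Lambda$ gives
\[
F=\bigoplus_{n\ge0}\Lambda\otimes_E A^{\otimes n},\qquad A=kX\otimes_E\Lambda ,
\]
where the tensor powers are over $E$. Thus $F$ is free over $\Lambda$ on both sides, and $F/(X)=\Lambda$. If $F'$ is generated by $\Lambda$ and a subset $X'\subseteq X$, then
\[
F=F'\oplus\big(F'\otimes_E k(X\setminus X')\otimes_E F\big).
\]
The setting is left-right symmetric, so all the results of this section and the next have left-handed versions.

\begin{definition}
A $\Lambda$-submodule $M_0$ of an $F$-module $M$ is a \emph{core} if $M_0\otimes_\Lambda F\to M$ is surjective and its kernel is generated by \emph{linear relations}, that is, by elements of $M_0\oplus(M_0\otimes_E kX)$.
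\end{definition}

There are three sources of cores. First, by adding generators for the initial segments of monomials (Higman's trick), any finite presentation can be rewritten so that its relations have the form $\sum g_ia_i=0$ or $g_iax=g_j$, with $a,a_i\in\Lambda$ and $x\in X$. Hence a finitely presented module has a finitely generated core containing any given finite subset. Second, an $F'$-module $M'$ is a core of $M'\otimes_{F'}F$. Third, if $K$ is generated by a subset of a core $M_0$ of $M$, then the image of $M_0$ is a core of $M/K$.

\begin{lemma}\label{core}
Let $M_0$ be a core of $M$. Write $M_0\otimes_E kX=G_0\oplus G$, where $G_0$ is the subspace that multiplication carries into $M_0$. Then $M=M_0\oplus(G\otimes_E F)$. If $K\subseteq M$ is a submodule with $K\cap M_0=0$, then $K=N\otimes_\Lambda F$ for a torsionless $\Lambda$-submodule $N\subseteq K$ containing $K\cap G\Lambda$.
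\end{lemma}
\begin{proof}
Make $M_0\oplus(G\otimes_EF)$ an $F$-module by letting the arrows act on $M_0$ through $G_0\oplus G\to M_0\oplus G$. This module is generated by $M_0$, maps to $M$, and satisfies every linear relation that holds in $M$. So it is $M$.

Thus $M=\bigoplus_{n\ge0}M_n$, with $M_1=G\otimes_E\Lambda$, with $M_{n+1}=M_n\otimes_EA$ for $n\ge1$, and with $M_0A\subseteq M_0+M_1$. Define degrees and leading terms accordingly. Let $K_n\subseteq M_n$ be the space of leading terms of degree $n$ of elements of $K$, and choose a complementary subspace $K_n'$. As $K_0=0$, multiplication $K\otimes_EA\to M$ raises degrees by one, and on leading terms it is the inclusion $K_n\otimes_EA\subseteq M_{n+1}$. It is therefore injective, and
\[
M=M^\circ\oplus KA,\qquad M^\circ=M_0\oplus M_1\oplus\bigoplus_{n\ge1}K_n'A ,
\]
where neither projection raises degrees. Put $N=K\cap M^\circ$, so that $K=N\oplus KA$. Iterating this, and using induction on degree, gives $K=\bigoplus_jN\otimes_EA^{\otimes j}=N\otimes_\Lambda F$. Finally, $N$ embeds in the free $\Lambda$-module $M/M_0$.
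\end{proof}

\begin{corollary}\label{chi}
\leavevmode
\begin{itemize}
\item[i.)] A finitely generated torsionless $F$-module has the form $N\otimes_\Lambda F$, with $N$ finitely generated and torsionless. In particular, $F$ is coherent.
\item[ii.)] There is an additive integer valued function $\chi$ on finitely presented $F$-modules such that $\chi(N\otimes_\Lambda F)=\chi(N)$.
\item[iii.)] Let $M_0$ be any core of a finitely presented module $M$, and let $K\subseteq M$ be finitely generated. Then $K^\circ=(K\cap M_0)F$ is finitely generated, and $\chi(K)\ge\chi(K^\circ)$, with equality only if $K=K^\circ$.
\end{itemize}
\end{corollary}
\begin{proof}
i.) Left multiplication by arrows embeds a free module in another one in such a way that it misses the obvious core. Apply Lemma \ref{core}. The module $N\cong (N\otimes_\Lambda F)\otimes_F\Lambda$ is finitely generated, hence finitely presented.

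ii.) The ideal $(X)\cong F\otimes_EA$ is a free left module, so $\Tor_i^F(-,\Lambda)=0$ for $i\ge2$. Set $\chi(M)=\chi(M\otimes_F\Lambda)-\chi(\Tor_1^F(M,\Lambda))$. This is additive, and $\Tor_1^F(N\otimes_\Lambda F,\Lambda)=0$ because $F$ is free over $\Lambda$.

iii.) The image of $M_0$ is a core of $M/K^\circ$ which meets $K/K^\circ$ trivially. So $K/K^\circ=N\otimes_\Lambda F$ with $N$ finitely generated and torsionless. This module is finitely presented, and $\chi(N)>0$ unless $N=0$.
\end{proof}

\begin{definition}
A finitely presented $F$-module $M$ is
\begin{itemize}
\item \emph{positive} if $\chi(K)>0$ for all nonzero finitely generated $K\subseteq M$;
\item \emph{negative} if $\chi(M/K)<0$ for all proper finitely generated $K\subset M$;
\item \emph{semistable} if $\chi(M)=0$ and $\chi(K)\ge0$ for all finitely generated $K\subseteq M$.
\end{itemize}
An \emph{atom} is a nonzero semistable module with no proper nonzero semistable submodule. A \emph{lattice} is a positive module with $\chi=1$.
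\end{definition}

For $\Lambda=k$, the semistable modules are Cohn's torsion modules. The following facts come directly from the additivity of $\chi$, and will be used freely. The semistable modules are closed under kernels, images, cokernels and extensions, and the atoms are the simple objects among them. There are no nonzero maps from a negative module to a semistable one, or from a semistable module to a positive one. Finitely generated torsionless modules are positive. A nonzero map from a lattice to a positive module is injective. If $L\subseteq L'$ are lattices, then $L'/L$ is semistable, and its semistable submodules correspond to the lattices between $L$ and $L'$.

\begin{lemma}\label{chain}
Let $W$ be a semistable module with a finitely generated core $W_0$.
\begin{itemize}
\item[i.)] Every semistable $K\subseteq W$ equals $(K\cap W_0)F$. Hence $W$ has the ascending chain condition on semistable submodules.
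\item[ii.)] Let $(K_t)$ be a nonempty downward directed family of semistable submodules. Put $N_t=K_t\cap W_0$ and $N=\bigcap_tN_t$. Then $NF$ is semistable, and $\chi(N_t/N)=0$ for some $t$.
\end{itemize}
\end{lemma}
\begin{proof}
For i.), note that $0=\chi(K)\ge\chi(K^\circ)\ge0$ and use Corollary \ref{chi}.

For ii.), choose a finite dimensional subspace $H$ of linear relations which generates the kernel of $W_0\otimes_\Lambda F\to W$. Let $N'$ be $N$ or one of the $N_t$, and let $H'$ be the image of $H$ in $(W_0/N')\otimes_\Lambda F$. Since $N'F\cap W_0=N'$, the space $H'$ meets $W_0/N'$ trivially. By considering leading terms we see that $H'F\cong H'\otimes_EF$. Therefore
\[
\chi(W/N'F)=\chi(W_0/N')-\chi(H'\otimes_EF).
\]
The kernel of $H\to H'$ is $H\cap(N'\oplus (N'\otimes_EkX))$. As $H$ is finite dimensional, this kernel is the same for $N$ as for some $N_t$. For that $t$,
\[
-\chi(NF)=\chi(W/NF)=\chi(W/K_t)+\chi(N_t/N)=\chi(N_t/N)\ge0 .
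\]
But $\chi(NF)\ge0$, so all these numbers vanish.
\end{proof}

We now describe the maps that we intend to invert. Let $M\ne0$ be positive, with $\chi(M)=n$. Let $v_j\in Me_{i_j}$, for $1\le j\le m$, be nonzero elements such that $M/\sum v_jF$ is negative (possibly zero). Only finitely many arrows are needed to present $M$ and the $v_j$. So we can write $M=M'\otimes_{F'}F$ with $v_j\in M'$, where $X'$ omits distinct arrows $y_{jl}\in e_{i_j}Fe$, for $1\le j\le m$ and $1\le l\le n$. Put
\[
w_l=\sum_j v_jy_{jl}.
\]
The map $\alpha:(eF)^n\to M$ given by $w_1,\dots,w_n$ will be called a \emph{generic map} for $(M;v_1,\dots,v_m)$.

\begin{lemma}\label{generic}
A generic map is injective, and its cokernel is an atom.
\end{lemma}
\begin{proof}
We use the core $M'$, with $G=M'\otimes_Ek(X\setminus X')$. The $w_l$ are linearly independent elements of $Ge$. So $\alpha$ is injective, and its image misses $M'$. It remains to show that a finitely generated $K\supseteq\im\alpha$ with $\chi(K)\le n$ is either $\im\alpha$ or $M$.

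If $K$ contains every $v_j$, then $M/K$ is a quotient of a negative module and has $\chi\ge0$, so $K=M$. Suppose not. Put $\bar M'=M'/(K\cap M')$, and pass to $\bar M=M/K^\circ=\bar M'\otimes_{F'}F$. Some $\bar v_j$ is nonzero, so the $\bar w_l$ are still linearly independent elements of the corresponding space $\bar Ge$. Thus $\sum\bar w_l\Lambda\cong(e\Lambda)^n$ is a direct summand of $\bar M$ as a $\Lambda$-module. By Lemma \ref{core}, $K/K^\circ=N\otimes_\Lambda F$, where $N=(\sum\bar w_l\Lambda)\oplus N'$ and $N'$ is torsionless. Now
\[
n\ge\chi(K)=\chi(K^\circ)+n+\chi(N').
\]
Hence $K^\circ=0$ and $N'=0$, that is, $K=\im\alpha$.
\end{proof}

\begin{lemma}\label{dual}
Let $\alpha:V\to V'$ be an injective map of finitely generated free modules whose cokernel is an atom. Suppose that $\Lambda=k$ or that $\alpha$ is generic. Then $\alpha^*$ is injective and its cokernel is an atom.
\end{lemma}
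\begin{proof}
Put $n=\chi(V)=\chi(V')$. Let $K$ be finitely generated, with $\im\alpha^*\subseteq K\subseteq V^*$ and $\chi(K)\le n$. Write $K=F\otimes_\Lambda N$ as in Corollary \ref{chi}. Since $F$ is flat over $\Lambda$, we have $K^*=N^*\otimes_\Lambda F$. So $K^*$ is positive, $\chi(K^*)=\chi(K)$, and $K\to K^{**}$ is injective with cokernel $F\otimes_\Lambda(N^{**}/N)$.

The map $\alpha$ factors as $V\to K^*\to V'$. The image of $K^*$ contains $\im\alpha$, so it has $\chi\ge n$. It follows that $\chi(K)=n$, that $K^*\to V'$ is injective, and that one of the two factors of $\alpha$ is an isomorphism. Taking $K=\im\alpha^*$ shows that $\alpha^*$ is injective. It is not surjective, as $\alpha$ is not an isomorphism. We must show that $K$ is $\im\alpha^*$ or $V^*$.

If $K^*\to V'$ is an isomorphism, then so is $V'^*\to K\to K^{**}$, and $K=\im\alpha^*$. Otherwise $K^{**}\to V^*$ is an isomorphism, and $V^*/K\cong F\otimes_\Lambda(N^{**}/N)$. This is zero if $\Lambda=k$. If $\alpha$ is generic, it is enough to show that $\coker\alpha^*$ has no nonzero map to a module $M=F\otimes_\Lambda N''$. Such a map is given by elements $u_1,\dots,u_n\in eM$ with
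\[
\sum_{j,l}\varphi(v_j)\,y_{jl}\,u_l=0\qquad\text{for all }\varphi\in V'^*.
\]
Here we take $V'$ with its standard basis over $F'$. Choose for $\varphi$ a coordinate projection with $\varphi(v_1)\ne0$; then all $\varphi(v_j)$ lie in $F'$. Since $M$ contains $F'\otimes_Ek(X\setminus X')\otimes_EM$, and the arrows $y_{jl}$ are distinct, every $u_l$ is zero.
\end{proof}

\section{Localization and the Noetherian Condition}

\begin{definition}
A set $\Sigma$ of maps between finitely generated free $F$-modules is \emph{ample} if its members are injective, their cokernels are atoms, and it contains a generic map for each $(V;v_1,\dots,v_m)$ as above with $V$ free.
\end{definition}

Fix an ample set $\Sigma$. Let $\cU$ be the class of modules isomorphic to cokernels of its members, and let $\hF$ be the universal localization of $F$ at $\Sigma$. Recall \cite[Chapter 4]{Sc} that the $\hF$-modules form the full subcategory of $F$-modules $M$ for which $\Hom_F(\alpha,M)$ is bijective for all $\alpha\in\Sigma$. Equivalently, $\Hom_F(U,M)=0=\Ext^1_F(U,M)$ for all $U\in\cU$. For any $M$, the map $M\to M\otimes_F\hF$ is the universal map to such a module.

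Let $\cE$ be the class of modules having a finite filtration with factors in $\cU$. It is closed under semistable submodules and quotients. Call a module \emph{negligible} if it is a directed union of submodules in $\cE$. The functor $-\otimes_F\hF$ kills negligible modules. It also kills negative modules, because ampleness makes each of them a quotient of a member of $\cU$.

The next lemma is a standard construction with perpendicular categories; compare \cite{Sc2}.

\begin{lemma}\label{reflect}
Suppose that $\Hom_F(U,M)=0$ for all $U\in\cU$. Then $M\to M\otimes_F\hF$ is injective, with negligible cokernel. If $\Hom_F(W,M)=0$ for all semistable $W$, then the same is true of $M\otimes_F\hF$.
\end{lemma}
\begin{proof}
Each of the two vanishing conditions passes to a nonsplit extension $0\to M\to M^+\to U\to0$ with $U\in\cU$. Indeed, let $f:W\to M^+$, with $W$ in $\cU$ or semistable as the case may be. The kernel $W_1$ of $W\to U$ maps into $M$, so it is killed by $f$. If $f\neq0$, then $W/W_1\cong U$ and $f$ splits the extension.

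The functors $\Hom_F(U,-)$ and $\Ext^1_F(U,-)$ commute with directed unions. Well-order the classes in the groups $\Ext^1_F(U,M)$. For each in turn, form the extension given by its image, unless that image is already zero; take unions at limit stages. Repeat the whole process countably many times. The union $\widetilde M$ is an $\hF$-module, and it inherits the vanishing conditions from $M$. A map from $M$ to an $\hF$-module extends uniquely at each step, so $\widetilde M=M\otimes_F\hF$.

Finally, $\widetilde M/M$ is negligible by transfinite induction. For the successor step, an extension of $U$ by a directed union is pushed out from an extension of $U$ by one of its terms.
\end{proof}

Put $Z=e\hF$. By Lemma \ref{reflect}, $Z$ is the directed union of its submodules $L_0\supseteq eF$ with $L_0/eF\in\cE$. Finitely generated submodules of $L_0$ have $\chi\ge0$, and none is nonzero and semistable. So each $L_0$ is a lattice. We call these lattices \emph{standard}.

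\begin{proposition}\label{lattices}
Let $0\ne u\in Ze$.
\begin{itemize}
\item[i.)] Every finitely generated $F$-submodule $K\subseteq Z$ containing $u$ lies in a lattice $L\subseteq K\hF$ such that $L/K$ is negative.
\item[ii.)] Let $L_0$ be a standard lattice and $J$ an $\hF$-submodule of $Z$, both containing $u$. Then $J\cap L_0$ is a lattice, $J/(J\cap L_0)$ is negligible, and $J=(J\cap L_0)\hF$.
\end{itemize}
\end{proposition}
\begin{proof}
Note that $uF\cong eF$ is a lattice.

i.) Choose a standard lattice $L_0\supseteq K$, and a finitely generated core of $W=L_0/uF$ containing generators of $K/uF$. Apply Lemma \ref{chain} ii.) to the family of all semistable submodules containing $K/uF$. It shows that the family has a smallest member. So there is a smallest lattice $L$ with $K\subseteq L\subseteq L_0$. A finitely generated $K'$ with $K\subseteq K'\subsetneq L$ has $\chi(K')\ge2$, so $L/K$ is negative. Hence $L\hF/K\hF$, which is a quotient of $(L/K)\otimes_F\hF$, is zero.

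ii.) By i.), $J$ is a directed union of lattices $L$ containing $u$. Working modulo $uF$ inside a larger standard lattice $L_1$, we see that $L\cap L_0$ is a lattice. Moreover, $L/(L\cap L_0)$ is a semistable submodule of $L_1/L_0$, so it lies in $\cE$. Thus $J/(J\cap L_0)$ is negligible, and $J=(J\cap L_0)\hF$. By Lemma \ref{chain} i.), the directed union $J\cap L_0$ of the lattices $L\cap L_0$ is one of them.
\end{proof}

\begin{theorem}\label{noeth}
The ring $T=e\hF e$ is a right noetherian domain, and $M\mapsto Me$ is an equivalence from $\hF$-modules to $T$-modules.

Let $\rho\ge1$ be an ordinal. Suppose that, for each finitely generated $\Lambda$-module, there is an ordinal $\nu<\rho$ such that all its subquotients with $\chi=0$ have Krull dimension at most $\nu$. Then $\rK T\le\rho$.
\end{theorem}
\begin{proof}
A generic map for $(e_iF;e_i)$ shows that $e_i\hF$ is a finite direct sum of copies of $Z$. So $Z$ is a finitely generated projective generator, with endomorphism ring $T$, and this gives the equivalence. A nonzero endomorphism of $Z$ is nonzero, hence injective, on each standard lattice. Thus $T$ is a domain.

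Every nonzero $\hF$-submodule of $Z$ contains some $0\ne u\in Ze$. Fix $u$, a standard lattice $L_0$ containing it, and a finitely generated core $W_0$ of $L_0/uF$. By Proposition \ref{lattices} and Lemma \ref{chain},
\[
J\longmapsto N(J)=\big((J\cap L_0)/uF\big)\cap W_0
\]
is an injective order preserving map from the $\hF$-submodules of $Z$ containing $u$ to the $\Lambda$-submodules of $W_0$. So $Z$ is noetherian.

Let $\nu<\rho$ be the bound for $W_0$, and let $J_1\supseteq J_2\supseteq\cdots$ contain $u$. By Lemma \ref{chain} ii.), $N(J_t)/\bigcap_sN(J_s)$ has $\chi=0$ for some $t$, and so has Krull dimension at most $\nu$. Therefore almost all the factors $N(J_s)/N(J_{s+1})$, and with them almost all the $J_s/J_{s+1}$, have Krull dimension less than $\nu$. This says that $\Kdim(Z/u\hF)\le\nu$. Now apply (K).
\end{proof}

\section{A Principal Ideal Domain with Many Differentials}

In this section $\Lambda=k$, so $F=k\langle X\rangle$ and finitely generated torsionless modules are free. Fix an infinite cardinal $\kappa\ge|k|$. Let $X$ be the disjoint union of sets $X_0,X_1,\dots$ of cardinality $\kappa$. Choose $Y\subset X_1$ and $Y'\subset X_0$ so that these sets and their complements in $X_1$ and $X_0$ have cardinality $\kappa$, and fix a bijection $y\mapsto y'$ from $Y$ to $Y'$. Grade $F=\bigoplus F_n$ by giving $X_n$ degree $n$. Let $\sigma$ be the automorphism which acts on $F_n$ as $(-1)^n$, and let $\iota$ be the anti-automorphism which reverses words.

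\begin{definition}
A \emph{differential} is a linear map $\delta:F\to F$ of degree $-1$ such that $\delta^2=0$, $\delta(y)=y'$ for all $y\in Y$, and
\[
\delta(ab)=\delta(a)\sigma(b)+a\delta(b).
\]
A \emph{$\delta$-connection} on a module $M$ is a linear map $d:M\to M$ such that $d(ma)=d(m)\sigma(a)+m\delta(a)$. If also $d^2=0$, we call $M$ a \emph{differential module} and put $H(M)=\ker d/\im d$.
\end{definition}

Note that $\sigma\delta=-\delta\sigma$, and that $\tilde\delta=\sigma\iota\delta\iota$ is again a differential. Homology is an $F_0$-module, and a short exact sequence of differential modules gives an exact triangle of homology modules.

Let $\Sigma$ be the set of injective square matrices over $F$ whose cokernel is an atom that has no $\delta$-connection for any differential $\delta$. It is essential that $\Sigma$ is chosen once, for all differentials at the same time.

\begin{lemma}\label{sigma}
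Consider a generic map $\alpha:F^n\to M$, formed with $y_{jl}\in Y$ and with $X'=X\setminus\{y_{jl},y_{jl}'\}$. Its cokernel lies in $\cU$; in particular, $\Sigma$ is ample. Moreover, $\Sigma$ is stable under $\sigma$ and under $\alpha\mapsto\iota(\alpha)^{t}$.
\end{lemma}
\begin{proof}
By Lemma \ref{generic}, $U=\coker\alpha$ is an atom. As torsionless finitely generated modules are free and $\chi(U)=0$, it is presented by an injective square matrix. If $d$ is a $\delta$-connection on $U$, then
\[
0=d(w_1)=\sum_jd(v_j)\sigma(y_{j1})+\sum_jv_jy_{j1}' .
\]
Setting every $y_{jl}$ equal to zero gives the quotient $M'\otimes_{F'}F'\langle y_{jl}'\rangle$ of $U$. There the first sum vanishes and the second does not, a contradiction.

Now let $\alpha$ be any $n\times n$ matrix. A $\delta$-connection on $\coker\alpha$ lifts to one on $F^n$, and these are the maps $v\mapsto\delta(v)+\beta\sigma(v)$ with $\beta\in M_n(F)$. So $\coker\alpha$ has a $\delta$-connection if and only if
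\[
\delta(\alpha)\in\alpha M_n(F)+M_n(F)\sigma(\alpha).
\]
This condition holds for $(\alpha,\delta)$ if and only if it holds for $(\sigma(\alpha),\delta)$, and if and only if it holds for $(\iota(\alpha)^t,\tilde\delta)$. Together with Lemma \ref{dual}, this proves the last assertion.
\end{proof}

Put $C=\hF$. It contains $F$ and has cardinality $\kappa$, and $\sigma$ and $\iota$ extend to it. A differential $\delta$ extends uniquely to a map on $C$ with the same product rule, because the homomorphism
\[
a\longmapsto\begin{pmatrix}a&\delta(a)\\0&\sigma(a)\end{pmatrix}
\]
from $F$ to the triangular matrices over $C$ inverts $\Sigma$. By uniqueness, the identities $\sigma\delta=-\delta\sigma$ and $\tilde\delta=\sigma\iota\delta\iota$ hold on $C$. So does $\delta^2=0$, as $\delta^2$ is a derivation vanishing on $F$.

\begin{proposition}\label{pid}
The ring $C$ is a simple left and right principal ideal domain.
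\end{proposition}
\begin{proof}
By Theorem \ref{noeth}, $C$ is a domain. By Proposition \ref{lattices}, a nonzero right ideal has the form $LC$ for a lattice $L$. Apply Lemma \ref{sigma} to $L$ and a finite set of generators. We obtain $w\in L$ with $L/wF\in\cU$, and then $LC=wC$. The anti-automorphism $\iota$ deals with left ideals.

For $x\in X$, let $\partial_x:F\to C\otimes_kC$ be the derivation, for the outer bimodule structure, which sends $x$ to $1\otimes1$ and the other letters to zero. It extends to $C$, since a matrix which is invertible modulo a nilpotent ideal is invertible. Let $aC$ be a nonzero two-sided ideal. The element $a$ is a polynomial in finitely many letters and in the entries of finitely many inverses $\alpha^{-1}$. So $\partial_x(a)=0$ for some $x$. Write $xa=ac$. Then $1\otimes a=a\,\partial_x(c)\in aC\otimes_kC$, whence $1\in aC$.
\end{proof}

Fix a differential $\delta$ for the next two lemmas. The first is the reason for our choice of $\Sigma$.

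\begin{lemma}\label{acyclic}
A negligible differential module $M$ has $H(M)=0$.
\end{lemma}
\begin{proof}
For any submodule $B$, the map $B\to M/B$ induced by $d$ is $\sigma$-semilinear. Twisting by $\sigma$ preserves $\cU$. So if $B\in\cE$, then the image of this map lies in $\cE$, and $B+dB$ is a differential submodule in $\cE$. We may therefore assume that $M\in\cE$, and use induction on its length in the category of semistable modules.

If $M\ne0$, choose $U\subseteq M$ with $U\in\cU$. The map $U\to M/U$ is nonzero, since $U$ has no $\delta$-connection. It is thus injective, and $U+dU$ is a differential submodule with zero homology. The quotient of $M$ by it is a shorter member of $\cE$.
\end{proof}

The first part of the following proof is a special case of a principle for cofibrant differential graded algebras \cite[\S9.4]{Po}.

\begin{lemma}\label{finite}
Suppose that $H(F)$ is concentrated in degree $0$, and that the ring $S=H(F)=F_0/\delta(F_1)$ is right noetherian. Then $H(M)$ is a noetherian $F_0$-module whenever $M$ is a finitely presented differential module or a $\delta$-stable right ideal of $C$.
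\end{lemma}
\begin{proof}
Let $N$ be the kernel of $F\to S$. It is a graded ideal with zero homology, so there is a linear map $h:N\to N$ of degree $1$ with $h\delta+\delta h=1$.

Suppose first that $M$ is free of finite rank. It suffices to show that $H(MN)=0$, since then $H(M)\cong H(M/MN)$ is a subquotient of a finitely generated $S$-module. Give $M\otimes_kN$ the differential $d\otimes\sigma+1\otimes\delta$. Then multiplication $M\otimes_kN\to MN$ commutes with differentials. For $f\in F$ put
\[
\phi_f(m\otimes a)=mf\otimes a-m\otimes fa .
\]
The standard sequence $0\to F\otimes_k kX\otimes_k N\to F\otimes_k N\to N\to0$ and the freeness of $M$ show that the kernel $\Omega$ of multiplication is $\bigoplus_{x\in X}\im\phi_x$, and that each $\phi_x$ is injective. A direct calculation gives
\[
d\phi_x=\phi_{\sigma(x)}(d\otimes\sigma)+\phi_x(1\otimes\delta)+\phi_{\delta(x)}(1\otimes\sigma).
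\]
The image of $\phi_{\delta(x)}$ lies in the sum of the $\im\phi_z$ for letters $z$ of degree lower than $x$. So filtering $\Omega$ by the degree of $x$ gives factors which are direct sums of copies of $M\otimes_kN$, with differential $\pm d\otimes\sigma+1\otimes\delta$. For either sign, $1\otimes h$ is a contracting homotopy. Hence $\Omega$ and $M\otimes_kN$ have zero homology, and so has $MN$.

Next let $M$ be finitely presented, with generators $g_1,\dots,g_r$. The free module on symbols $p_i,dp_i$ is a differential module, and it maps onto $M$ by $p_i\mapsto g_i$ and $dp_i\mapsto dg_i$. The kernel is free of finite rank. The exact triangle reduces us to the previous case.

Finally, let $J\ne0$ be a $\delta$-stable right ideal of $C$. By Proposition \ref{lattices} ii.), there is a lattice $L_1\subseteq J$ with $J/L_1$ negligible. The $F$-module $K=L_1+\delta(L_1)$ is finitely generated and $\delta$-stable. By Proposition \ref{lattices} i.), there is a lattice $L$ with $K\subseteq L\subseteq J$ and $L/K$ negative. Now $\delta$ induces a semilinear map from $L/K$ to $C/L$, which is a directed union of semistable modules. This map must be zero, so $L$ is $\delta$-stable. As $J/L$ is negligible, Lemma \ref{acyclic} gives $H(J)\cong H(L)$, and $L$ is finitely presented.
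\end{proof}

\begin{theorem}\label{universal}
Let $S$ be a nonzero noetherian $k$-algebra of dimension at most $\kappa$. There is a noetherian subalgebra $T\subseteq C$ such that:
\begin{itemize}
\item[i.)] $C$ is finitely generated as a left and as a right $T$-module;
\item[ii.)] $\mathfrak aC=C=C\mathfrak a$ for every nonzero ideal $\mathfrak a$ of $T$;
\item[iii.)] $T$ has a least nonzero ideal $I$, and $T/I\cong S$;
\item[iv.)] $\rK T=\rK S+1$ and $\lK T=\lK S+1$.
\end{itemize}
\end{theorem}
\begin{proof}
We build a free resolution of $S$ in the usual way. Choose a surjection $\pi:F_0\to S$ with $\pi(Y')=0$. Let $\delta$ vanish on $X_0$, send $y$ to $y'$, and map $X_1\setminus Y$ onto a spanning set of $\ker\pi$. For $n\ge1$, let it map $X_{n+1}$ onto a spanning set of the cycles in $F_n$; these involve only $X_0,\dots,X_n$. Then $\delta$ is a differential, and $H(F)=S$ is concentrated in degree $0$.

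Let $T$ be the kernel of $\delta$ on $C$, and put $I=\delta(C)$. Then $T$ is a subalgebra and $I$ is a nonzero ideal of it. As $C/F$ is negligible, Lemma \ref{acyclic} gives
\[
T/I=H(C)\cong H(F)=S .
\]
The differential $\tilde\delta$ has kernel $\iota(T)$ and homology $S^{\mathrm{op}}$. So each assertion that we prove on the right also holds on the left.

Let $\mathfrak j$ be a right ideal of $T$, and put $J=\mathfrak jC$. We have $\delta(tc)=t\delta(c)$ for $t\in T$. So $J$ is $\delta$-stable, and
\begin{equation}\label{sandwich}
\delta(J)=\mathfrak jI\subseteq\mathfrak j\subseteq J\cap T .
\end{equation}
The quotient $(J\cap T)/\delta(J)=H(J)$ is an $S$-module, and it is noetherian by Lemma \ref{finite}. Along an ascending chain of right ideals $\mathfrak j$, the extension $J$ is eventually constant, and then the chain stops by \eqref{sandwich}. So $T$ is noetherian.

i.) Consider the set of all sums $\sum a_i\delta(b_i)$, where $a_i,b_i\in C$ and $\sum a_ib_i=0$. For such a sum,
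\[
\sum a_i\delta(b_ic)=\Big(\sum a_i\delta(b_i)\Big)\sigma(c)\qquad(c\in C).
\]
So the set is a two-sided ideal of $C$. It contains $1\cdot\delta(y)-y\cdot\delta(1)=y'$, and hence contains $1$. Choosing the sum to be $1$, we get $C=\sum a_iI=\sum a_iT$.

ii.) The bimodule $C/\mathfrak aC$ is finitely generated over $T$ on the left, and torsion over $C$ on the right. Its right annihilator is a finite intersection of nonzero right ideals, so it is a nonzero ideal of $C$. Thus $C/\mathfrak aC=0$.

iii.) If $\mathfrak a$ is a nonzero ideal, then $I=\delta(\mathfrak aC)=\mathfrak aI\subseteq\mathfrak a$.

iv.) By (K), $\rK T\ge\rK S+1$. Conversely, take a descending chain of right ideals of $T$ containing some $c\ne0$. Since $C/cC$ has finite length, their extension $J$ is eventually constant. By \eqref{sandwich}, the tail of the chain is a chain in the finitely generated $S$-module $H(J)$. So $\Kdim(T/cT)\le\rK S$, and (K) applies again.
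\end{proof}

\begin{Rem}
If some $y'$ were a unit of $C$, then $1=\delta(y'^{-1}y)$ would lie in $I$. So $C$ is not a division ring, and its Krull dimension is exactly $1$. Part iv.) shows that a finite extension of noetherian domains can lower the Krull dimension by an arbitrarily large amount.
\end{Rem}

\section{Links and Incomparability}

Call a subalgebra of $C$ \emph{good} if it is $C$ itself or one of the rings $T$ of Theorem \ref{universal}. A good subalgebra is a noetherian domain which satisfies i.) and ii.) of that theorem. It has a least nonzero ideal, and this ideal is necessarily idempotent. We first realize a given partially ordered set without any links.

\begin{lemma}\label{poset}
For every finite partially ordered set $\Pi$ there is a noetherian algebra $S$ of dimension at most $\kappa$ such that the prime spectrum $\{Q_p:p\in\Pi\}$ of $S$ is order isomorphic to $\Pi$, every $S/Q_p$ is isomorphic to a good subalgebra, and every ideal of $S$ is idempotent.
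\end{lemma}
\begin{proof}
We use induction, starting from the zero ring for the empty set. Let $p\in\Pi$ be minimal, and let $S'$, with primes $Q'_q$, be an algebra for $\Pi\setminus\{p\}$. Put $J=\bigcap_{q>p}Q'_q$. The primes containing $J$ are exactly the $Q_q'$ with $q>p$. Choose a good subalgebra $T$, with least nonzero ideal $I$, such that $T/I\cong S'/J$. (If $J=S'$, take $T=I=C$.) Let
\[
S=S'\times_{S'/J}T .
\]
This ring maps onto $S'$ and onto $T$, with kernels $K=0\times I$ and $Q_p=J\times0$ whose intersection is zero. So $S$ is noetherian, and each prime contains one of the kernels. The only prime which does not contain $K$ is $Q_p$. It is contained in the preimage $Q_q$ of $Q_q'$ exactly when $q>p$, and it contains no such preimage. This gives the first two properties.

The ideal $K$ is minimal and idempotent. Let $\mathfrak a$ be any ideal of $S$. Its image in $S'$ is idempotent, so $\mathfrak a=\mathfrak a^2+(\mathfrak a\cap K)$. But $\mathfrak a\cap K$ is $0$ or $K$, and so it lies in $\mathfrak a^2$.
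\end{proof}

\begin{theorem}\label{links}
Let $\Pi$ be a finite partially ordered set, and let $\Gamma\subseteq\Pi\times\Pi$. There is a noetherian $k$-algebra $R$ whose prime ideals can be listed as $(P_p)_{p\in\Pi}$ so that $P_p\subseteq P_q$ if and only if $p\le q$, and $P_p\rightsquigarrow P_q$ if and only if $(p,q)\in\Gamma$.
\end{theorem}
\begin{proof}
Take $S$ as in Lemma \ref{poset}, and identify each $S/Q_p$ with a good subalgebra. Let $B_{rs}$ be $C$, regarded as an $S$-bimodule through $S/Q_r$ on the left and $S/Q_s$ on the right. It is finitely generated on both sides. Put $B=\bigoplus_{(r,s)\in\Gamma}B_{rs}$, and let $R=S\oplus B$ be the trivial extension, in which $B^2=0$. Then $R$ is noetherian, and its primes are the ideals $P_p=Q_p\oplus B$.

Since $Q_p\cap Q_q$ is idempotent, it equals $Q_pQ_q$. By Theorem \ref{universal} ii.), $Q_pB_{rs}$ is zero if $p\le r$ and is $B_{rs}$ otherwise, and similarly on the right. Hence
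\[
(P_p\cap P_q)/P_pP_q\;\cong\;B/(Q_pB+BQ_q)\;\cong\bigoplus_{\substack{(r,s)\in\Gamma\\ r\ge p,\ s\ge q}}B_{rs}.
\]
A summand with $r>p$ is torsion as a left module over the domain $R/P_p$, and one with $s>q$ is torsion as a right $R/P_q$-module. The bimodule $B_{pq}$ is torsionfree on both sides. So there is a nonzero factor which is torsionfree on both sides if and only if $(p,q)\in\Gamma$.
\end{proof}

In the terminology of \cite[\S3]{V}, a ring satisfies (INC1) if no link $P\rightsquigarrow Q$ has $P\supsetneq Q$. It satisfies (INC2) if no prime receives links from two distinct comparable primes.

\begin{corollary}\label{inc}
There is a noetherian $k$-algebra $R$, of Krull dimension $2$ on both sides, with exactly two prime ideals $P_0\subsetneq P_1$, such that $P_p\rightsquigarrow P_q$ for all $p,q\in\{0,1\}$. It satisfies neither \textup{(INC1)} nor \textup{(INC2)}. There is also a noetherian domain which satisfies neither condition.
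\end{corollary}
\begin{proof}
Apply Theorem \ref{links} to a two-element chain, with $\Gamma=\Pi\times\Pi$. Here $R/P_0$ is a ring $T$ with $T/I\cong C$, and it has Krull dimension $2$ by Theorem \ref{universal} iv.). By the same theorem, $R$ is a factor ring of a noetherian domain. A link in a factor ring gives a link between the preimages.
\end{proof}

The dimension cannot be lowered. In a noetherian ring of Krull dimension at most $1$, the larger of two comparable primes has an artinian factor ring and the smaller does not. A link between them would contradict Lenagan's theorem that a noetherian bimodule of finite length on one side has finite length on the other \cite[Chapter 8]{GW}.

\begin{Rem}
In the ring of Corollary \ref{inc}, all six conditions of \cite[Corollary 3.8]{V} fail at $P_0$. By \cite[Theorem 2.5 and Proposition 1.11]{V}, the second alternative of the main lemma occurs for each of the four ordered pairs of primes. The first alternative also occurs, for $P=P_0$ and $Q=P_1$. To see this, let $M$ be the injective hull of $T/I$ over $T=R/P_0$. It is faithful, so $U=\operatorname{ann}_M(I)$ is a proper essential submodule, and $M/U$ is fully faithful over $T$ because $I=I^2$. Thus the pair $(P,Q)$ does not determine which alternative holds.
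\end{Rem}

\section{Left and Right Krull Dimension}

We now apply Theorem \ref{noeth} to ranked algebras whose modules with $\chi=0$ are large on one side and small on the other.

Let $B$ be a $k$-algebra which is a noetherian domain. Let $\Lambda(B)$ be free over $B$ on idempotents $e_0,e_1,\dots$ and elements $d_1,d_2,\dots$, all commuting with $B$, where
\[
d_i=e_{i-1}d_ie_i,\qquad d_id_{i+1}=0 .
\]
A finitely generated right module $N$ is a bounded complex $Ne_0\to Ne_1\to\cdots$ of finitely generated $B$-modules. For right and left modules respectively, put
\[
\chi(N)=\sum_{i\ge1}\operatorname{rank}_B(Ne_i),\qquad \chi(N)=\sum_{i\ge0}\operatorname{rank}_B(e_iN).
\]
The term $i=0$ is omitted on the right only. This is the source of the asymmetry.

\begin{lemma}\label{lambdaB}
The algebra $\Lambda=\Lambda(B)$ is ranked, with $e=e_0$. Moreover:
\begin{itemize}
\item[i.)] finitely generated right modules have Krull dimension at most $\rK B$;
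\item[ii.)] if $\lK B\le1$, then finitely generated left modules with $\chi=0$ have finite length;
\item[iii.)] a nonzero right module $N$ with $N=Ne_0$ has no finite free resolution.
\end{itemize}
\end{lemma}
\begin{proof}
Conditions a.) and d.) of Definition \ref{ranked} and the additivity of $\chi$ are clear. A torsionless module is torsionfree over $B$. On the right, $d_1$ acts injectively on $Ne_0$ when $N$ is torsionless. This gives b.).

Passing to the quotient division ring of $B$ preserves $\chi$ and commutes with duals of finitely generated modules. So for c.) we may assume that $B$ is a division ring. The indecomposable torsionless modules are then $e_i\Lambda$ and $d_i\Lambda$ on the right, and $\Lambda e_i$ and $\Lambda d_i$ on the left, with $\Lambda d_1\cong\Lambda e_0$. Both $e_i\Lambda$ and $\Lambda e_i$ have $\chi=1$ for $i=0$, and $\chi=2$ otherwise. The modules $d_i\Lambda$ and $\Lambda d_i$ have $\chi=1$. Finally, $(d_i\Lambda)^*\cong\Lambda d_i$ for $i\ge1$, and $(\Lambda d_i)^*\cong d_i\Lambda$ for $i\ge2$. This proves c.).

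Statements i.) and ii.) hold already for the underlying $B$-modules; in ii.) these are torsion. For iii.), a free right module is an exact complex $0\to Ne_0\to Ne_1\to\cdots$, and so the same is true of any module with a finite free resolution.
\end{proof}

\begin{theorem}\label{krull}
For all ordinals $\lambda,\rho\ge1$ there is a $k$-algebra $T$ which is a noetherian domain with $\lK T=\lambda$ and $\rK T=\rho$.
\end{theorem}
\begin{proof}
We use induction on $\max(\lambda,\rho)$. Put $B_0=k$. For $1\le\nu<\max(\lambda,\rho)$, let $B_\nu$ be a noetherian domain over $k$ of left Krull dimension $1$ and right Krull dimension $\nu$. The direct sum
\[
\Lambda=\bigoplus_{\nu<\rho}\Lambda(B_\nu)\ \oplus\ \bigoplus_{\nu<\lambda}\Lambda(B_\nu)^{\mathrm{op}}
\]
is ranked; for $e$ we take the first idempotent of any summand. Form $F$ as in \S1. Let $\Sigma$ be the set of maps $\alpha$ between finitely generated free right modules such that $\alpha$ and $\alpha^*$ are both injective and both have an atom as cokernel. By Lemmas \ref{generic} and \ref{dual} and their left-handed versions, $\Sigma$ and $\Sigma^*$ are ample. They have the same universal localization $\hF$. So Theorem \ref{noeth} applies on both sides, and $T=e\hF e$ is a noetherian domain. By symmetry, it is enough to show that $\rK T=\rho$.

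A finitely generated right $\Lambda$-module involves only finitely many of the summands. Consider its subquotients with $\chi=0$. By Lemma \ref{lambdaB}, their components over $\Lambda(B_\nu)$ have Krull dimension at most $\nu<\rho$, and their components over $\Lambda(B_\nu)^{\mathrm{op}}$ have finite length. Theorem \ref{noeth} gives $\rK T\le\rho$.

For the reverse inequality, fix $\nu<\rho$. Let $e_0$ and $d_1$ belong to the summand $\Lambda(B_\nu)$, and put $N=e_0\Lambda/d_1\Lambda$. Its submodules are the right ideals of $B_\nu$, so $\Kdim N=\nu$. All its subquotients have $\chi=0$.

Let $\bar N=N/N'$ be a quotient of $N$. By Corollary \ref{chi} and Lemma \ref{chain}, the module $\bar N\otimes_\Lambda F$ is semistable, and its semistable submodules have the form $N''\otimes_\Lambda F$ with $N''\subseteq\bar N$. None of these lies in $\cU$. For otherwise, applying $-\otimes_F\Lambda$ to a presentation from $\Sigma$ would give a free resolution of $N''$ of length one, contrary to Lemma \ref{lambdaB} iii.). Hence $\Hom_F(U,\bar N\otimes_\Lambda F)=0$ for all $U\in\cU$. By Lemma \ref{reflect}, $\bar N$ embeds in $\bar N\otimes_\Lambda\hF$.

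It follows that $N'\hF\cap N=N'$ inside $N\otimes_\Lambda\hF$, for every submodule $N'\subseteq N$. So
\[
N\otimes_\Lambda\hF=e_0\hF/d_1\hF
\]
has Krull dimension at least $\nu$. A generic map shows that $e_0\hF\cong e\hF$, and $d_1\hF\ne0$ by Lemma \ref{reflect}. Under the equivalence of Theorem \ref{noeth}, the displayed module therefore corresponds to $T/J$ for a nonzero right ideal $J$. By (K), $\rK T\ge\nu+1$. This holds for every $\nu<\rho$, so $\rK T\ge\rho$.
\end{proof}

All our constructions use infinitely many free variables, and they do not answer the following.

\begin{Ques}
Can a noetherian algebra which is finitely generated over a field have a link between comparable prime ideals, or different left and right Krull dimensions?
\end{Ques}

\end{document}
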